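\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand\an{\mathrm{an}}
\newcommand\comb{\mathrm{comb}}
\newcommand\met{\mathrm{met}}
\newcommand\cT{\mathcal T}
\newcommand\cR{\mathcal R}
\newcommand\cE{\mathcal E}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cH{\mathcal H}
\newcommand\cL{\mathcal L}
\newcommand\cN{\mathcal N}
\newcommand\cP{\mathcal P}
\newcommand\cU{\mathcal U}
\newcommand\cW{\mathcal W}
\newcommand\sG{\mathsf G}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\K{\mathbb K}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
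\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Op}{Op}

\begin{document}

\title[Torsion forms and Morse--Bott functions]
{The geometric model of a fibrewise Morse--Bott function and the
localization of equivariant analytic torsion forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach a flat superconnection of finite rank to every fibrewise
Morse--Bott function on a bundle of closed manifolds. With its help we
localize the equivariant Bismut--Lott torsion form at the critical set, see
Theorem~\ref{T:main}. This extends a theorem of Burghelea--Haller to families
and to actions of compact Lie groups, and removes its transversality
hypothesis. The proof does not use the Bismut--Zhang theorem.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

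Let $\pi:M\to B$ be a smooth bundle over a compact connected base, with
closed fibres $Z$ of dimension $n$, and let $E$ be a flat complex vector
bundle over $M$. Let a compact Lie group $G$ act on $M$ and $E$, preserving
each fibre and the flat connection, and fix $\gamma\in G$. All geometric data
below are $G$--invariant, and a subscript $\gamma$ denotes the fixed point
set. A horizontal distribution $T^HM$, a metric $g$ on $TZ$ and a Hermitian
metric $\mu$ on $E$ determine the equivariant analytic torsion form
$$
\cT_\an^M\in\Omega^{\mathrm{even}}(B)
$$
of Bismut--Lott \cite{BL95} and Bismut--Goette \cite{BG01}. For $\gamma=1$ its
component of degree zero is $\frac12\sum_q(-1)^qq\log\det'\Delta^q$. Our aim
is to compute this form, modulo exact forms, from a Morse--Bott function.

Let $f:M\to\R$ be fibrewise Morse--Bott, see Definition~\ref{D:MB}. Its
critical set $\Sigma$ is a bundle over $B$. The Hessian splits the normal
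bundle as $N=N^+\oplus N^-$, with ranks $n_\pm$. Let $S$ run through the
$G$--orbits of connected components of $\Sigma$, and put $\ind(S)=n_-$ and
$E_S=E|_S\otimes\mathcal O_{N^-}$, where $\mathcal O$ is the orientation
bundle. Give $S\to B$ the restricted metrics and the horizontal distribution
$TS\cap(T^HM\oplus N)$, with $N\subseteq TZ$ the $g$--normal bundle. We obtain
torsion forms $\cT_\an^S$ with coefficients in $E_S$, and two graded flat
bundles over $B$,
$$
H=H^*(M/B;E),\qquad V=\bigoplus_SH^{*-\ind(S)}(S/B;E_S).
$$
The function $f$ acts on $V$ by multiplication. The following result replaces
the geometric complex, which is only available under a transversality
condition.

\begin{theorem}\label{T:model}
\
\begin{enumerate}
\item Every fibrewise Morse--Bott function has a model in the sense of
Definition~\ref{D:model}. This is a flat superconnection $A$ on $V$ with a
fibrewise quasi-isomorphism $\phi:(\Omega(B;V),A)\to(\Omega(M;E),d)$, both
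triangular with respect to $f$.
\item If $f|_\Sigma$ is locally constant, the model can be chosen so that
$\phi$ identifies the spectral sequence of $V$, filtered by $f$, with the
spectral sequence of the sublevel sets of $f$ in the fibres.
\end{enumerate}
\end{theorem}

A model gives two forms $\cT_\comb$ and $\cT_\met$, by finite dimensional
constructions, see section~\ref{SS:comb}. A third form $\cR$ is obtained by
integrating the odd characteristic form of $(E,\mu)$ against the
Mathai--Quillen current of $\grad f$, see section~\ref{SS:R}. It vanishes if
$\mu$ is parallel.

We also need a characteristic form. Let $W$ be a Euclidean vector bundle with
a metric connection of curvature $R$ and a parallel isometry $\gamma$. Let
$(e^{i\vartheta},ix)$ run through the formal joint eigenvalues of
$(\gamma,R)$ on $W\otimes\mathbb C$, and put $\vartheta_k=\vartheta+2\pi k$.
Expanding in powers of $x$, set
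\begin{equation}\label{E:I}
I(W)=\frac\pi4\sum_{(\vartheta,x)}\lim_{K\to\infty}\Biggl(
\sum_{|k|\le K,\ \vartheta_k\ne0}\frac{(1-x/\vartheta_k)^{-3/2}}{|\vartheta_k|}
-\sum_{0<|k|\le K}\frac1{2\pi|k|}\Biggr).
\end{equation}
Such a class first occurs in \cite{BZ94} in degree zero, and in \cite{BG01} in
general. We write $\equiv$ for equality modulo exact forms and $e$ for the
Euler form of a vertical tangent bundle. Here is our main result.

\begin{theorem}\label{T:main}
For all invariant data $T^HM$, $g$, $\mu$, every invariant fibrewise
Morse--Bott function $f$, and every model of $f$,
\begin{multline*}
\cT_\an^M\equiv\sum_S(-1)^{\ind(S)}\cT_\an^S+\cT_\comb+\cT_\met+\cR\\
+\sum_S(-1)^{\ind(S)}\int_{S_\gamma/B}\tr(\gamma|E_S)\,
\bigl(I(N^+)-I(N^-)\bigr)\wedge e(S_\gamma/B).
\end{multline*}
\end{theorem}

No transversality is assumed, the metrics are arbitrary near $\Sigma$, and the
critical values may cross as one moves in $B$. If they are constant, the
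model can be eliminated from the statement. In that case the sublevel sets
give a spectral sequence $(E_r,d_r)$ of flat bundles over $B$ with $E_1=V$.
Its pages inherit metrics from the $L^2$--metric on $V$, so they have finite
dimensional Bismut--Lott torsion forms $\cT(E_r,d_r)$.

\begin{corollary}\label{C:spec}
If $f|_\Sigma$ is locally constant, Theorem~\ref{T:main} holds with
$\cT_\comb+\cT_\met$ replaced by
$\sum_{r\ge1}\cT(E_r,d_r)+\cT(E_\infty,H)$. The last form compares the metric
on $E_\infty$ with the $L^2$--metric on $H$, see \eqref{E:gr}.
\end{corollary}

\begin{remark}
If $B$ is a point and $\gamma=1$, then $I=0$. Corollary~\ref{C:spec} becomes
the formula of Burghelea--Haller \cite[Theorem~2]{BH04}, now for every
Morse--Bott function. The filtration by the index is replaced by the
filtration by critical values; they agree if $f$ is
self-indexing.\footnote{In \cite{BH04}, $\log T_\an$ and $\log T_\comb$ are
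printed with the opposite sign. The circle shows that the sign of
\cite{BL95}, used here, is the one which matches their other two terms.}
In general the last term of Theorem~\ref{T:main} cannot be omitted, see
section~\ref{S:spheres}.
\end{remark}

For Morse functions the result is due to Bismut--Zhang \cite{BZ92,BZ94} when
$B$ is a point, and to Bismut--Goette \cite{BG01} for equivariant families, in
both cases under the Smale condition. Goette \cite{G01} removed this condition
for families without group action. Puchol--Yan \cite{PY24} admit birth--death
points, which we do not treat, in a relative formula for unitary $E$ under
the Smale condition. A Morse--Bott formula for families is proposed as a
conjecture in the last chapter of \cite{BG01}; we quote this from memory and
have not compared normalizations. For trivial $G$, Corollary~\ref{C:spec}
should also be accessible through the functoriality theorem of Ma \cite{M02}
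and the gluing formula of Puchol--Zhang--Zhu \cite{PZZ20}.

The proof uses none of these comparison theorems. It does follow
\cite{BZ92,BG01} in integrating a closed form over a rectangle of Witten
deformations. The harmonic oscillator along a critical manifold goes back to
\cite{B86}. The definitions of a model and of $\cT_\comb$ adapt those of
\cite{G01}; for homological perturbation in Morse--Bott theory see also
\cite{Z24}. Two devices keep the analysis short. Mapping cones, as in the
relative torsion of \cite{BFK01}, remove the exponentially small eigenvalues.
And, as in \cite{BFK96}, we only determine constant terms of asymptotic
expansions.

\subsection*{Conventions}
Commutators are graded, and $\str(P)$ is the supertrace of $\gamma P$. We omit
the factor $(2\pi i)^{-k}$ which \cite{BL95,BG01} attach to torsion forms of
degree $2k$ and odd characteristic forms of degree $2k+1$. Euler and Thom
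forms have their usual normalization. In fibre integrals the fibre variables
come last. For a real parameter $s$ we put
$\int_a^b(\alpha_s+ds\wedge\beta_s)=\int_a^b\beta_s\,ds$. The letters $c,C$
denote positive constants which may change from line to line. Finally,
$$
\chi=\str(1|V),\qquad\chi_f=\str(f|V),\qquad
\nu=\tfrac14\str\bigl((n_+-n_-)|V\bigr).
$$

\section{The geometric model}

\subsection{Morse--Bott functions}

\begin{definition}\label{D:MB}
A function $f:M\to\R$ is \emph{fibrewise Morse--Bott} if the set $\Sigma$ of
its fibrewise critical points is a submanifold, $\pi|_\Sigma$ is a submersion,
and the fibrewise Hessian is non-degenerate on the normal bundle
$p:N\to\Sigma$.
\end{definition}

The equivariant Morse lemma with parameters gives Euclidean metrics on $N^\pm$
and a tubular neighbourhood $\{|y|<3r\}\subseteq N$, embedded in $M$ over $B$,
on which
$$
f=p^*(f|_\Sigma)+q,\qquad q(y)=\tfrac12\bigl(|y^+|^2-|y^-|^2\bigr).
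$$
There we identify $E$ with $p^*(E|_\Sigma)$. Fix a cutoff function
$\rho(|y|)\in[0,1]$ which is $1$ for $|y|\le r$ and $0$ for $|y|\ge2r$.

Using metric connections on $N^\pm$, a horizontal distribution and a vertical
metric for $\Sigma\to B$ lift to such data for $N\to B$. We call
$(T^HM,g,\mu)$ \emph{compatible} if, on the tubular neighbourhood, $T^HM$ and
$g$ arise in this way and $\mu=p^*(\mu|_\Sigma)$. Compatible data exist if $r$
is small.

\subsection{Models}

Let $\cE$ and $\cC$ be the bundles of fibrewise forms, so that
$$
\Omega(B;\cE)=\Omega(M;E),\qquad
\Omega(B;\cC)=\bigoplus_S\Omega^{*-\ind(S)}(S;E_S).
$$
Hodge theory for auxiliary metrics contracts the fibrewise complex $\cC$ onto
$V$. The remaining part of $d$ raises the form degree on $B$. The homological
perturbation lemma therefore gives a flat superconnection $A^0$ on $V$, whose
components of form degree zero and one are $0$ and the Gauss--Manin
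connection. It also gives $\Omega(B)$--linear chain maps
$\sigma:\Omega(B;V)\to\Omega(B;\cC)$ and $\sigma'$ in the other direction,
inducing the identity in fibrewise cohomology, with
\begin{equation}\label{E:hpl}
\sigma'\sigma=1,\qquad1-\sigma\sigma'=[d,K_\Sigma].
\end{equation}
All these operators respect the connected components of the fibres of
$\Sigma$. We keep them fixed.

Regard $V$ as a bundle over the finite covering of $B$ formed by these
components. An $\Omega(B)$--linear operator between any two of $\cE,\cC,V$
then has a fibrewise Schwartz kernel. We say that it \emph{has gain $a$} if
the kernel is supported in $\{f(x)\ge f(x')+a\}$, where $x$ is the output
variable. Gains add under composition and are kept by commutators with $d$ and
$A^0$. An operator whose gain exceeds $\max f-\min f$ is zero.

For $0<\delta\le r^2/8$ choose a Thom form $U$ of $N^-$ supported in
$\{|y^-|^2\le2\delta\}$. We take it invariant, as a twisted form, under $G$
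and under $-1$. Put
$$
J\beta=\rho\,p^*\beta\wedge U,\qquad\iota=J\sigma.
$$

\begin{definition}\label{D:model}
A \emph{model} of $f$ consists of a flat superconnection $A$ of total degree
one on $V$ and an $\Omega(B)$--linear chain map
$\phi:(\Omega(B;V),A)\to(\Omega(M;E),d)$ of degree zero which is a fibrewise
quasi-isomorphism. We require that, for some $\delta$ and $U$, the operators
$A-A^0$ and $\phi-\iota$ have gain $2\delta$.
\end{definition}

\subsection{Proof of Theorem~\ref{T:model}}

Call an operator \emph{admissible} if it has gain $-C\delta$, and write
$P\sim0$ if $P$ has gain $\epsilon-C\delta$. Here $\epsilon>0$ and $C$ are
independent of $\delta$. Let $\Int\omega=\int_{N^-/\Sigma}\rho\,\omega$. Then
$\Int$ and $J$ are admissible, $\Int J=1$, and $[d,\Int]\sim0\sim[d,J]$, by
the position of the support of $d\rho$. We claim that
\begin{equation}\label{E:approx}
1-J\Int\sim[d,K_1]\quad\text{with $K_1$ admissible.}
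\end{equation}

Given a compactly supported form $\omega$ on $N$, integrate the product of
pull backs
$$
\omega(\cos s\,y^+,\ \cos s\,y^-+\sin s\,w)\wedge U(\cos s\,w-\sin s\,y^-)
$$
over $w\in N^-$. The result is $\omega$ for $s=0$ and
$p^*(\int_{N^-/\Sigma}\omega)\wedge U$ for $s=\pi/2$. Integration in $s$ gives
an operator $K_0$ such that $[d,K_0]$ is the difference of these two maps. On
the support of the integrand the argument $y'$ of $\omega$ satisfies
$|y'^+|\le|y^+|$ and $|y'^-|^2\ge|y^-|^2-2\delta$. So $K_0$ has gain
$-\delta$. Now
$$
\Theta:=1-J\Int-[d,\rho K_0\rho]=(1-\rho^2)-d\rho\,K_0\,\rho+\rho\,K_0\,d\rho.
$$
Each summand begins or ends with a factor supported outside $\{|y|<r\}$.

Let $\psi$ be the time one map of $-\grad f$. The flow gives
$1-\psi^*=[d,K_2]$, where $\psi^*$ and $K_2$ have gain $0$. Along a trajectory
of duration one which starts or ends outside $\{|y|<r\}$, the function $f$
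drops by a definite amount. Hence $\psi^*\Theta\psi^*\sim0$. Since
$[d,\Theta]=-[d,J\Int]\sim0$, we get
$$
\Theta=(1-\psi^*)\Theta+\psi^*\Theta(1-\psi^*)+\psi^*\Theta\psi^*
\sim[d,K_2\Theta+\psi^*\Theta K_2].
$$
This proves \eqref{E:approx}.

Put $\iota'=\sigma'\Int$. By \eqref{E:hpl} and \eqref{E:approx} we have
$\iota'\iota=1$ and $1-\iota\iota'\sim[d,K]$ with $K$ admissible. Replacing
$K$ by $K(1-\iota\iota')$, we may assume $K\iota=0$. On $\cE\oplus V[1]$ let
$$
\cD_0=\begin{pmatrix}d&\iota\\0&-A^0\end{pmatrix},\qquad
\K=\begin{pmatrix}K&0\\\iota'&0\end{pmatrix}.
$$
Then $\cD_0^2\sim0$ and $1-[\cD_0,\K]\sim0$. Fix $\delta<\epsilon/8$ so small
that these two operators have gain $\epsilon/2$ and $\K$ has gain
$-\epsilon/8$. Define $e_k=\cD_k^2$ and $\cD_{k+1}=\cD_k-\K e_k$. As $e_k$
commutes with $\cD_k$,
$$
e_{k+1}=\bigl(1-[\cD_k,\K]+\K e_k\K\bigr)e_k.
$$
By induction, $e_k$ vanishes on $\cE$ and has gain $\epsilon/2+k\epsilon/4$,
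and $\cD_k-\cD_0$ has gain $3\epsilon/8$. For large $k$ we thus have $e_k=0$
and $\cD_k=\left(\begin{smallmatrix}d&\phi\\0&-A\end{smallmatrix}\right)$.
Moreover $1-[\cD_k,\K]$ has positive gain, so it is nilpotent. Hence the cone
of $\phi$ is fibrewise acyclic, and (1) follows.

For (2), let $c_1<c_2<\cdots$ be the critical values, and take $3\delta$
smaller than the gaps between them. The map $\phi$ sends the part of $V$ where
$f\ge c_k$ to forms vanishing near $\{f\le c_k-\frac32\delta\}$, so it is
filtered. On $\{f\le c_k+\delta\}$ these forms agree with those given by
$\iota$. Hence $\phi$ induces the Thom isomorphism on the first pages.\qed

\section{Torsion}

\subsection{Analytic torsion}

Consider $(\cE,d)$, $(\cC,d)$, or a graded bundle of finite rank with a flat
superconnection of total degree one. Denote the superconnection by $A$ and the
grading operator by $\Gamma$. For a metric $m$, which in the first two cases
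is an $L^2$--metric, let $A^*$ be the adjoint superconnection and put
$$
X=\tfrac12(A-A^*),\qquad h(x)=xe^{x^2},\qquad\theta(A,m)=\str h(X).
$$
This is minus the odd form of \cite{BL95}. We recall the facts
\eqref{E:var}--\eqref{E:dan} from \cite[Sections~I--III]{BL95} and
\cite[Chapters~1 and~3]{BG01}.

The form $\theta$ is closed. A path of metrics $m_s$ is a metric over
$B\times[0,1]$, and
\begin{equation}\label{E:var}
\tilde\theta(m_0,m_1):=\int_0^1\theta(A,m_s)
=-\frac12\int_0^1\str\bigl(m_s^{-1}\dot m_s\,h'(X_s)\bigr)ds
\end{equation}
has differential $\theta(A,m_1)-\theta(A,m_0)$. Modulo exact forms it does not
depend on the path.

Let $\mathsf H$ be the fibrewise cohomology, with its Hodge metric $[m]$. Put
$\kappa=\log4-\gamma_{\mathrm E}-2$, where $\gamma_{\mathrm E}$ is Euler's
constant, so that $\int_a^\infty h'(i\sqrt t/2)\,dt/t=\kappa-\log a+o(1)$ as
$a\to0$. The limit
\begin{equation}\label{E:tau}
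\tau(A,m)=\lim_{b\to\infty}\Bigl(\int_1^b\theta(A,t^\Gamma m)
+\tfrac12\str(\Gamma|\mathsf H)(\log b-\kappa)\Bigr)
\end{equation}
exists, and $d\tau(A,m)=\theta(\mathsf H,[m])-\theta(A,m)$. For the
$L^2$--metric $m$ on $\cE$, the analytic torsion form is
\begin{equation}\label{E:an}
\cT^M_\an=\lim_{a\to0}\Bigl(\int_a^1\theta(d,t^\Gamma m)
-\tfrac n4\chi(\log a-\kappa)\Bigr)+\tau(d,m).
\end{equation}
Writing $m_H=[m]$, it satisfies
\begin{equation}\label{E:dan}
d\cT_\an^M=\theta(H,m_H)-\int_{M_\gamma/B}\theta(E,\mu)\wedge e(M_\gamma/B).
\end{equation}

Let $m^\Sigma$ be the $L^2$--metric on $\cC$. A shift of $\Gamma$ changes the
integrands in \eqref{E:tau} and \eqref{E:an} by a constant multiple of $dt/t$,
which the counterterms remove. Since $\dim(S/B)+2n_-=n-(n_+-n_-)$, the form
$\cT^\Sigma_\an=\sum_S(-1)^{\ind(S)}\cT^S_\an$ is therefore
\begin{equation}\label{E:anS}
\cT^\Sigma_\an=\lim_{a\to0}\Bigl(\int_a^1\theta(d,t^\Gamma m^\Sigma)
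-(\tfrac n4\chi-\nu)(\log a-\kappa)\Bigr)+\tau(d,m^\Sigma).
\end{equation}

For a metric $m'$ on $\mathsf H$ put
$\tau(A,m;m')=\tau(A,m)+\tilde\theta([m],m')$. The formula for $d\tau$ on
$B\times[0,1]$ gives
\begin{equation}\label{E:anom}
\tau(A,m_0;m')\equiv\tilde\theta(m_0,m_1)+\tau(A,m_1;m').
\end{equation}

We will often use the \emph{McKean--Singer argument}: if $\varphi$ is an even
function and an even invariant operator $P$ commutes with a path of odd
operators $X_s$, then $\str(P\varphi(X_s))$ is constant. Indeed, its
derivative is the supertrace of a commutator.

\subsection{Combinatorial and metric torsion}\label{SS:comb}

Let $(A,\phi)$ be a model, $m^V$ the $L^2$--metric on $V$, and $X^V_T$ the
operator $X$ of $(A,e^{-2Tf}m^V)$. We identify the fibrewise cohomology of $A$
with $H$ by means of $\phi$, and define
\begin{align*}
\cT_\comb&=\tau(A,m^V)-\tau(A^0,m^V)
-\int_0^\infty\bigl(\str(fh'(X_T^V))-\chi_f\bigr)dT,\\
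\cT_\met&=\tilde\theta([m^V],m_H).
\end{align*}
After conjugation by $e^{-Tf}$ we have
\begin{equation}\label{E:XV}
X^V_T=X^0+T\,df+O(e^{-2\delta T}),
\end{equation}
where $X^0$ belongs to $(A^0,m^V)$. By the McKean--Singer argument the
integrand decays exponentially. Likewise
$\theta(A,e^{-2Tf}m^V)-T\,d\chi_f$ tends to $\theta(A^0,m^V)$. Hence
\begin{equation}\label{E:dcomb}
d(\cT_\comb+\cT_\met)=\theta(H,m_H)-\theta(V,m^V),
\end{equation}
where $V$ carries the Gauss--Manin connection.

\subsection{The form $\cR$}\label{SS:R}

The Euler form in \eqref{E:dan} refers to the vertical projection of the
Levi-Civita connection of any metric on $M$ which extends $g$ and makes
$T^HM$ orthogonal to $TZ$. Let $\cU$ be the Thom form of Mathai--Quillen
\cite{MQ86} for this connection on $TZ_\gamma$, with Gaussian factor
$e^{-|\eta|^2/4}$. On $B\times[0,\infty)$, with second coordinate $v$, define
$$
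\alpha=\int_{M_\gamma/B}\theta(E,\mu)\wedge(v\grad f)^*\cU,
\qquad\text{and put}\qquad\cR=\int_0^\infty\alpha.
$$
Integrating first in $v$ produces the angular form used in \cite{BZ92,BH04}.

\begin{proposition}\label{P:R}
The integral converges, and
$$
d\cR=\sum_S(-1)^{\ind(S)}\int_{S_\gamma/B}\theta(E_S,\mu)\wedge e(S_\gamma/B)
-\int_{M_\gamma/B}\theta(E,\mu)\wedge e(M_\gamma/B).
$$
\end{proposition}

\begin{proof}
The form $\alpha$ is closed, and its value at $v=0$ is the last integral. Near
$\Sigma_\gamma$ substitute $\exp(w/v)$, with $w$ in the $g$--normal bundle
$N_\gamma$. Then $v\grad f$ is smooth in $1/v$, has length at least $c|w|$,
and equals $\operatorname{Hess}f(w)$ at $1/v=0$. So $\alpha$ extends smoothly
to $v=\infty$.

The Hessian is an automorphism of $N_\gamma$ of degree
$(-1)^{n_-}\det(\gamma|N^-)$. The fibre integral of $\cU$ over $N_\gamma$ is
the Euler form of the projected connection on $T(\Sigma_\gamma/B)$: in the
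Berezin integral for $\cU$, the Gaussian integral of the second fundamental
form supplies the correction term in the Gauss equation. By our choice of
horizontal distribution on $\Sigma$, this connection is the one defining
$e(\Sigma_\gamma/B)$. So the value of $\alpha$ at $v=\infty$ is the sum over
$S$.
\end{proof}

\subsection{The harmonic oscillator}

Write $c(w)=w^\flat\wedge{}-i_w$ and $\hat c(w)=w^\flat\wedge{}+i_w$. For a
skew matrix $R$ of two-forms on a Euclidean space with orthonormal basis
$e_i$, let
$$
\cL(R)=-\frac14\sum_i\bigl(\partial_i+(Ry)_i\bigr)^2
+\frac14\sum_{i,j}\langle e_i,Re_j\rangle\hat c(e_i)\hat c(e_j).
$$
Let $R$ be the curvature of $N^+\oplus N^-$ over $\Sigma_\gamma$. On forms on
a fibre of $N$ consider
$$
L_u=\cL(R)+\frac{u^2}4|y|^2+\frac u4\sum_j\pm c(e_j)\hat c(e_j),
\qquad e_j\in N^\pm,\quad u>0.
$$
This is minus the square of
$\frac12\sum\hat c(e_j)(\partial_j+(Ry)_j)+\frac u2c(\grad q)$. By the
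McKean--Singer argument, $\str e^{-sL_u}=(-1)^{n_-}\det(\gamma|N^-)$. Put
$$
\Xi(s,u)=\frac{\str(uq\,e^{-sL_u})}{\str e^{-sL_u}},\qquad
\Xi_0(u)=\Xi(1,u),\qquad\Xi_1(u)=(1+2\partial_s)\Xi(s,u)|_{s=1}.
$$

\begin{proposition}\label{P:I}
Let $\nu_0=(n_+-n_-)/4$. Then $\Xi_1(u)=\nu_0+O(1/u)$ as $u\to\infty$, and
$$
\lim_{a\to0}\lim_{b\to\infty}\Bigl(\Xi_0(a)+\int_a^b\Xi_1(u)\frac{du}u
-\nu_0\log b\Bigr)=I(N^+)-I(N^-)-\nu_0(\kappa+\log\pi).
$$
\end{proposition}

\begin{proof}
The scalar and the Clifford part of $L_u$ commute, and the latter cancels in
$\Xi$. So $\Xi$ is additive in $N$, and $N^-$ contributes with the opposite
sign. By the splitting principle it suffices to treat a plane in $N^+$ on
which $\gamma$ is the rotation by $\vartheta$ and $R$ is $x$ times the
infinitesimal rotation. A line counts as half a plane with $x=0$.

With $\lambda^2=u^2-x^2$ and polar angle $\beta$, the scalar part is
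$\frac14(-\sum\partial_i^2+\lambda^2|y|^2)-\frac x2\partial_\beta$. Its
equivariant heat trace is
$\frac12(\cosh(s\lambda/2)-\cos(\vartheta-sx/2))^{-1}$. Differentiating in
$\lambda^2$ and expanding in partial fractions,
$$
\Xi(s,u)=\frac u{2\lambda}\,
\frac{\sinh(s\lambda/2)}{\cosh(s\lambda/2)-\cos(\vartheta-sx/2)}
=\sum_{k\in\Z}\frac{su/2}{s^2u^2/4+\omega_k^2},
$$
where $\omega_k=|\vartheta_k|(1-sx/\vartheta_k)^{1/2}$, and $\omega_k=0$ if
$\vartheta_k=0$. The first assertion follows.

A term with $\vartheta_k=0$ contributes $2/u$ to $\Xi_0$ and $-2/u$ to
$\Xi_1$, hence nothing to the limit. The other terms vanish at $u=0$, and
their integral over $[0,b]$ against $du/u$ is
$\sum'\omega_k^{-1}\arctan(sb/2\omega_k)$. For $\vartheta=x=0$ this is
$\frac12(\log(sb/4\pi)+\gamma_{\mathrm E})+o(1)$, and $1+2\partial_s$ turns it
into $\frac12(\log b-\kappa-\log\pi)+o(1)$. In general, the difference from
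this special sum tends to
$\frac\pi2\lim_K(\sum'_{|k|\le K}\omega_k^{-1}-\sum'_{|k|\le K}|2\pi k|^{-1})$.
These limits are uniform for complex $s$ near $1$, so they may be
differentiated. Finally
$(1+2\partial_s)\omega_k^{-1}=|\vartheta_k|^{-1}(1-x/\vartheta_k)^{-3/2}$ at
$s=1$.
\end{proof}

\section{Proof of the main theorem}

\subsection{Mapping cones}

Each of our operators has the form $X=X_0+X_+$, where $X_0$ is skew-adjoint
and $X_+$ has positive form degree on $B$. Its resolvent
$\sG(z)=(z-X)^{-1}$ is the finite sum $\sum_k\sG_0(X_+\sG_0)^k$, where $\sG_0$
is the resolvent of $X_0$. If $\varphi$ is a polynomial times $e^{sx^2}$ with
$s>0$, then
\begin{equation}\label{E:cauchy}
\varphi(X)=\frac1{2\pi i}\int_{\operatorname{Re}z=\pm1}\varphi(z)\sG(z)\,dz.
\end{equation}
Suppose $X=D+W$, let $P$ be a projection commuting with $D$, and let
$\sG'=(z-PXP)^{-1}P$. Applying $\sG'$ to $(z-X)\sG=1$ gives
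\begin{equation}\label{E:compress}
\sG-\sG'=(1+\sG'W)(1-P)\sG.
\end{equation}

Let $\phi$ be a fibrewise quasi-isomorphism from a flat superconnection
$(V,A)$ to $(\cE,d)$ or $(\cC,d)$. Let $m'$ be a metric on $V$ and $m$ an
$L^2$--metric on the target. Give the cone of $\phi$ the metric
$t^\Gamma m\oplus s^{-2}t^\Gamma m'$, and let $\theta$ be the resulting closed
form on $B\times\{(s,t)\}$. Its $ds$--component is $s^{-1}\str(\Pi h'(X))$,
where $\Pi$ projects onto $V[1]$. As $s\to0$ this is $-\chi/s+O(1)$. Let
$\ell_a$ be the path which follows $t=1$ from $s=a$ to $s=1$ and then follows
$s=\sqrt t$ to infinity. Since the cone is acyclic, we may define
$$
\varrho(\phi)=\lim_{a\to0}\Bigl(\int_{\ell_a}\theta-\chi\log a\Bigr).
$$

\begin{lemma}\label{L:cone}
There is a universal constant $c_0$ such that, for any metric $m''$ on the
cohomology,
$\varrho(\phi)\equiv\tau(d,m;m'')-\tau(A,m';m'')+c_0\chi$.
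\end{lemma}

\begin{proof}
By Stokes' theorem we may replace the part $t\le b$ of $\ell_a$ by the
segments $\{s=a,\ 1\le t\le b\}$ and $\{t=b,\ a\le s\le\sqrt b\}$. Let $a\to0$
and then $b\to\infty$. The first segment contributes $\tau(d,m)-\tau(A,m')$.

On the second segment, conjugate to the metric with $s=t=1$. Then
$X=\sqrt b\,D+W$ with $\|W\|\le C(1+s)$, where $D$ is the operator $X_0$ of
the direct sum of the two complexes. Let $P$ project onto $\ker D$. As
$b\to\infty$, the operator $PXP$ tends to the operator $X$ of the cone of the
isomorphism induced by $\phi$ in cohomology, with the Hodge metrics. By
\eqref{E:cauchy} and \eqref{E:compress} the integrand converges accordingly.

The convergence is dominated. For $s\le1$ we have
$\str(\Pi h'(X))+\chi=O(s)$ uniformly, because $\Pi$ has finite rank. For
$1\le s\le\sqrt b$ the spectrum of $X_0$ has distance at least $cs$ from zero.
This follows from first order perturbation theory when $s/\sqrt b$ is small,
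and from acyclicity otherwise. So there the integrand is $O(e^{-cs^2})$.

The limiting integral has differential
$\theta(\mathsf H,[m'])-\theta(\mathsf H,[m])$. Using this on $B\times[0,1]$,
we see that it is congruent to $\tilde\theta([m],[m'])$ plus its value for
equal metrics. For equal metrics $X^2=X_{\mathsf H}^2-s^2/4$, and the
integrand is $-\chi h'(is/2)/s$.
\end{proof}

\subsection{The Witten deformation}

In this subsection the data are compatible. Let $X_{t,T}$ be the operator $X$
of $(\cE,d)$ for the metric $t^\Gamma e^{-2Tf}m$, and $X_t^\Sigma$ that of
$(\cC,d)$ for $t^\Gamma m^\Sigma$. Put $\varphi_0(x)=e^{x^2}$, $\varphi_1=h'$
and
$$
\Phi_j(t,T)=\str\bigl(f\varphi_j(X_{t,T})\bigr),\qquad u=tT,\qquad
v=\sqrt t\,T.
$$
By \eqref{E:var}, $\Phi_1$ is the $dT$--component of
$\theta(d,t^\Gamma e^{-2Tf}m)$. For a form $\beta$ on $\Sigma_\gamma$ write
$$
\langle\beta\rangle=\sum_S(-1)^{\ind(S)}\int_{S_\gamma/B}
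\tr(\gamma|E_S)\,\beta\wedge e(S_\gamma/B).
$$
The Lefschetz formula gives $\langle\nu_0\rangle=\nu$. The next three
propositions are proved in Appendix~\ref{A:analysis}.

\begin{proposition}\label{P:large}
\
\begin{enumerate}
\item For $T$ large and $T^{-1}\le t\le1$,
\begin{align*}
T(\Phi_1-\chi_f)&=\nu+O(t^{-c}T^{-1/2}),\\
\str(\Gamma h'(X_{t,T}))&=\str(\Gamma h'(X^\Sigma_t))+O(t^{-c}T^{-1/2}).
\end{align*}
\item Given a model $(A,\phi)$, there are chain maps $\phi_T$ homotopic to
$\phi$ such that $\varrho(\phi_T)\to\varrho(\sigma)$ as $T\to\infty$. Here
$\varrho(\sigma)$ refers to the metrics $m^\Sigma$ and $m^V$, and
$\varrho(\phi_T)$ refers to $e^{-2Tf}m$ and
$m_T^V=(T/\pi)^{(n_--n_+)/2}e^{-2Tf}m^V$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{P:middle}
For $t$ small, $u\ge t^{1/4}$ and $j=0,1$,
$$
T(\Phi_j-\chi_f)=\langle\Xi_j(u)\rangle+O\bigl(\sqrt t\,(1+u^{-c})\bigr).
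$$
\end{proposition}

\begin{proposition}\label{P:small}
Fix $\varepsilon>0$. For $t$ small and $0\le u\le t^\varepsilon$,
$$
\int_0^T\Phi_1(t,T')\,dT'-T\Phi_0(t,T)=\sum_it^{i/2}\Psi_i(v)+O(t),
$$
where $i$ runs through finitely many integers. As $v\to\infty$, each
$\Psi_i(v)$ has an asymptotic expansion in decreasing integer powers of $v$,
plus a multiple of $\log v$. Moreover $\Psi_0(v)\equiv\int_0^v\alpha$.
\end{proposition}

\subsection{Proof of Theorem~\ref{T:main}}

By \eqref{E:dan}, \eqref{E:dcomb} and Proposition~\ref{P:R}, the difference of
the two sides is closed. This also holds over $B\times[0,1]$, so its class
does not depend on $T^HM$, $g$ and $\mu$. We may thus take these compatible.
By de Rham's theorem it suffices to integrate over an arbitrary smooth cycle
in $B$. We do so tacitly, so that congruences become equalities.

Apply Stokes' theorem to $\theta(d,t^\Gamma e^{-2Tf}m)$ on
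$[a,1]\times[0,T]$, and use \eqref{E:anom} for the side $t=1$. This gives
\begin{multline}\label{E:stokes}
\int_a^1\theta(d,t^\Gamma m)+\tau(d,m)=\int_0^T\Phi_1(a,T')\,dT'\\
+\int_a^1\theta(d,t^\Gamma e^{-2Tf}m)+\tau(d,e^{-2Tf}m;m_H).
\end{multline}
Let $T\to\infty$. By Proposition~\ref{P:large}(1), the second term on the
right tends to $\int_a^1\theta(d,t^\Gamma m^\Sigma)$. By Lemma~\ref{L:cone}
and Proposition~\ref{P:large}(2), the third term is
$$
\tau(A,m_T^V;m_H)+\tau(d,m^\Sigma)-\tau(A^0,m^V)+o(1).
$$
From \eqref{E:var} and \eqref{E:XV} we get
$\tilde\theta(e^{-2Tf}m^V,m_T^V)=\nu\log(T/\pi)+o(1)$. So, by \eqref{E:anom},
the third term equals
$$
\cT_\comb+\cT_\met+\tau(d,m^\Sigma)-T\chi_f-\nu\log(T/\pi)+o(1).
$$
Now let $a\to0$ in \eqref{E:stokes}. With \eqref{E:an} and \eqref{E:anS} we
find
\begin{equation}\label{E:defect}
\cT^M_\an-\cT^\Sigma_\an-\cT_\comb-\cT_\met
=\nu(\kappa+\log\pi)+\lim_{t\to0}\mathcal I(t),
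\end{equation}
where
$$
\mathcal I(t)=\lim_{T\to\infty}\Bigl(\int_0^T(\Phi_1(t,T')-\chi_f)\,dT'
-\nu\log(tT)\Bigr).
$$
In particular, the limit in \eqref{E:defect} exists.

Choose an irrational $0<\varepsilon<\min(\frac14,\frac1{2c})$, with $c$ as in
Proposition~\ref{P:middle}, and put $T_1=t^{\varepsilon-1}$. Then
$\mathcal I=\mathcal I_1+\mathcal I_2$ with
\begin{align*}
\mathcal I_1&=\int_0^{T_1}\Phi_1\,dT-T_1\Phi_0(t,T_1),\\
\mathcal I_2&=T_1\bigl(\Phi_0(t,T_1)-\chi_f\bigr)+\lim_{b\to\infty}
\Bigl(\int_{t^\varepsilon}^bT(\Phi_1-\chi_f)\frac{du}u-\nu\log b\Bigr).
\end{align*}

In $\mathcal I_2$ replace $T(\Phi_j-\chi_f)$ by $\langle\Xi_j(u)\rangle$. Fix
a large $K$. By Proposition~\ref{P:middle}, the error from $u\le t^{-K}$ is
$O(t^{1/2-c\varepsilon}|\log t|)$. By Propositions~\ref{P:large}(1)
and~\ref{P:I}, the error from $u\ge t^{-K}$ tends to zero as well. Hence
Proposition~\ref{P:I} gives
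$$
\lim_{t\to0}\mathcal I_2=\langle I(N^+)-I(N^-)\rangle-\nu(\kappa+\log\pi).
$$

Consequently $\mathcal I_1$ converges too. By Proposition~\ref{P:small} it is,
up to $o(1)$, a finite linear combination of terms $t^{i/2}v^k$ and
$t^{i/2}\log v$ with $v=t^{\varepsilon-1/2}$. Such a sum can only converge to
its constant term. As $\varepsilon$ is irrational, only $i=k=0$ gives a
constant. So the limit is the constant term in the expansion of $\Psi_0$,
which is $\cR$. Inserting both limits in \eqref{E:defect} completes the
proof.\qed

\section{Torsion of sphere bundles}\label{S:spheres}

Two examples test the last term of Theorem~\ref{T:main}.

Let $W\to B$ be a Euclidean bundle of odd rank and $M$ the sphere bundle of
$W\oplus\R$, with $G$ and $E$ trivial. The height function has two critical
sections, with $N^+=W$ and $N^-=W$. In positive degree
Corollary~\ref{C:spec} gives $\cT^M_\an\equiv2I(W)$. Take $W=L\oplus\R$ with
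$L$ a complex line bundle, and restore the powers of $2\pi i$. The class in
degree $4k>0$ is then
$$
(-1)^k\,\frac{(4k+1)!}{2^{4k}((2k)!)^2}\,
\frac{\zeta(2k+1)}{(2\pi)^{2k}}\,c_1(L)^{2k},
$$
which is the known value, compare \cite{BG01}.

Next let $M$ be a circle, $B$ a point, $E$ trivial and $\gamma$ a reflection.
Let $f$ have minima at the two fixed points, and two maxima. Then
$\cT^M_\an=\cT_\met=\cR=0$ and $\cT_\comb=-\log2$. By \eqref{E:I}, each
minimum contributes $\frac12\log2$, as the theorem requires.

\appendix

\section{Proofs of Propositions~\ref{P:large}, \ref{P:middle}
and~\ref{P:small}}\label{A:analysis}

\subsection{Notation}

We work over a point of $B$, and all estimates are uniform in that point. Put
$\hbar=\sqrt t$ and $\eta=v\grad f$. We conjugate by $t^{\Gamma/2}e^{-Tf}$, so
that the metric is fixed. Until section~\ref{AA:getzler} we also multiply
$k$--forms on $B$ by $\hbar^k$. This changes the components of a trace by
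fixed powers of $\hbar$, which all our estimates can absorb. The operator
$X_{t,T}$ becomes
\begin{equation}\label{E:X}
X=\hbar X_{1,0}+\tfrac12c(\eta)+v\,d^Hf,\qquad
-X^2=-\hbar^2X_{1,0}^2+\tfrac14|\eta|^2+uL_1.
\end{equation}
Here $d^Hf$ is the horizontal differential. The operator $L_1$ is a fixed
bundle endomorphism, because the principal symbol of $X_{1,0}$ is a multiple
of $\hat c$, which anticommutes with $c(\eta)$ and $d^Hf$.

The letter $\varphi$ denotes an even function as in \eqref{E:cauchy}. Each is
a product $\varphi'\varphi''$ of two such functions, where the primes are only
labels. We use this to pass from operator norms to trace norms
$\|\cdot\|_1$: a difference of products is estimated by the operator norm of a
difference of factors, times the trace norm of the other factor.

\subsection{The normal bundle}

Let $X^N$ be the operator \eqref{E:X} on the whole of $N$. Assume that $T$ is
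large and $t\le T^{1/2}$. In the coordinate $Y=\sqrt T\,y$, fibrewise forms on
$N$ are forms on $\Sigma$ with values in $E\otimes\cH$, where $\cH$ is the
bundle of $L^2$--forms in $Y$. The differential of $N$ is the sum of the
differential in $Y$, the covariant differential of $\cH$, and the contraction
with $RY$. Accordingly
$$
X^N=\sqrt u\,Q+\hbar X^h+\hbar T^{-1/2}F+v\,d(f|_\Sigma).
$$
The terms are as follows.

First, $Q=\frac12(\sum\hat c(e_j)\partial_{Y_j}+c(\grad q))$, and
$\cN=-2Q^2$ is a harmonic oscillator with spectrum in $\{0,1,2,\dots\}$. Its
eigenbundles $\cH_j$ are parallel, their ranks grow polynomially, and
$\cH_0=\mathcal O_{N^-}$ in degree $n_-$. Next, $X^h$ is the operator $X$ of
$\Sigma\to B$, twisted by the unitary connection of $\cH$. It anticommutes
with $Q$ and equals $X_1^\Sigma$ on $\cH_0$. The endomorphism $F$ is linear in
$Y$ and maps $\cH_j$ to $\bigoplus_{|i-j|\le2}\cH_i$ with norm
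$O(\sqrt{1+j})$. The last term anticommutes with the others and has square
zero. It does not affect $\varphi(X^N)$, and we drop it except in the proof of
Lemma~\ref{L:loc}.

Let $\Lambda=(1+\cN)^{1/2}$ and $D=\sqrt u\,Q+\hbar X_0^h$. Call a quantity
\emph{tempered} if it is $O\bigl((|z|(1+\hbar)(1+u^{-1}))^c\bigr)$ for some
$c$, where $\operatorname{Re}z=\pm1$. No negative powers of $\hbar$ are
allowed here.

\begin{lemma}\label{L:apriori}
Fix $k\ge0$. For $T$ large, $\|D\sG(z)\|$ and
$\hbar^n\|\Lambda^k\varphi(X^N)\Lambda^k\|_1$ are tempered, and
$\str(f|_\Sigma\,\varphi(X^N))=\varphi(0)\chi_f$.
\end{lemma}

\begin{proof}
The operator $D$ is skew-adjoint and commutes with $\Lambda$, and
$-D^2=\frac u2\cN-t(X_0^h)^2$. Hence
$$
\|\hbar T^{-1/2}F\psi\|\le CT^{-1}\|D\psi\|+CT^{-1/4}\|\psi\|.
$$
So $X_0^N$ is skew-adjoint, with the same domain as $D$ and a uniformly
equivalent graph norm. The operator $\Lambda^kF\Lambda^{-k}-F$ is bounded, so
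conjugation by $\Lambda^k$ changes $X_0^N$ by $O(T^{-1/4})$. It follows that
$D\sG_0$ and $\Lambda^{k+1}\sG_0\Lambda^{-k}$ have tempered norms. As $X_+^N$
costs at most one power of $\Lambda$, the same holds for $\sG$, and likewise
for its adjoint.

On $\cH_j$ the Weitzenb\"ock formula reads
$-4(X_0^h)^2=\nabla^*\nabla+O(1+j)$. Thus
$-D^2\ge\frac t4\nabla^*\nabla+\frac u4j-Ct$ for large $T$. By Kato's
inequality, the heat trace of $\nabla^*\nabla$ is at most the rank times the
scalar heat trace. Summing over $j$, we see that $\hbar^n\|\sG(1)^l\|_1$ is
tempered for a fixed large $l$. The trace norm estimate follows by writing
$\varphi(x)=(1-x)^{-i}\cdot(1-x)^{2i}\varphi(x)\cdot(1-x)^{-i}$ with $i$
large.

These estimates hold along the segment from $X^N$ to $D$, and $\ker D=V$. The
McKean--Singer argument gives the last assertion.
\end{proof}

\subsection{The chain maps}

Let $U_T$ be the pull back of $U$ under $y\mapsto\sqrt T\,y$. The dilations
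give $U_T-U=d\Upsilon_T$, where $\Upsilon_T$ is supported in
$\{|y^-|^2\le2\delta\}$ and grows polynomially in $T$. Put
$$
k_T\beta=(-1)^{\deg\sigma\beta}\rho\,p^*\sigma\beta\wedge\Upsilon_T,\qquad
\phi_T=\phi+dk_T+k_TA,
$$
where $\deg$ is the form degree on $\Sigma$. Then $\phi_T$ differs from
$\beta\mapsto\rho\,p^*\sigma\beta\wedge U_T$ by an operator of gain $\delta$
and polynomial growth. After conjugation to the fixed metrics,
$$
\phi_T=\rho\,\iota_T+O(e^{-cT}),\qquad
\iota_T\beta=(T/\pi)^{(n_+-n_-)/4}e^{-Tq}\,p^*\sigma\beta\wedge U_T.
$$
In the coordinate $Y$ one sees that $\iota_T$ is uniformly bounded as a map to
$L^2$--forms on $N$, and exponentially small on $\{|y|\ge r/2\}$. Let $P$
project onto $\cH_0$, which is spanned by the unit vector
$(T/\pi)^{(n_++n_-)/4}e^{-T|y|^2/2}dy^-$. Since $U_T$ has integral one,
\begin{equation}\label{E:Piota}
P\iota_T=\sigma.
\end{equation}

Consider the operator $X$ of the cone of $\phi_T$, for $t\ge1$ and
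$s\le\sqrt t$. Its off-diagonal part is $\frac s2(\phi_T-\phi_T^*)$. We define
its counterpart $X^N$ by replacing $M$, $A$ and $\phi_T$ by $N$, $A^0$ and
$\iota_T$. After dropping $v\,d(f|_\Sigma)$, this differs from the previous
$X^N$ by an operator of finite rank and norm $O(\hbar)$. So the estimates of
Lemma~\ref{L:apriori} hold for it with $k=0$.

\subsection{Localization}

\begin{lemma}\label{L:loc}
Let $T^{-4/3}\le t\le T^{1/2}$. Then
$$
(1-\rho^2)\varphi(X),\qquad(1-\rho^2)\varphi(X^N),\qquad
\varphi(X)\rho-\rho\,\varphi(X^N)
$$
are $O(T^{-\infty})$ in trace norm. Moreover
$\str(a\varphi(X))=\str(a\varphi(X^N))+O(T^{-\infty})$ for $a=f,\Gamma$. The
same holds for the cones, with $\rho=1$ on $V$ and $a=\Gamma,\Pi$.
\end{lemma}

\begin{proof}
Give covectors on $B$ the length $T^{-1}$. This changes norms by a fixed power
of $T$ only. If $\psi$ is supported outside $\{|y|<r/2\}$, then
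$\|X\psi\|\ge cv\|\psi\|$. On $M$ this follows from \eqref{E:X}, as
$u=v^2/T$ and now $\|X_+\|=O(v/T)$. On $N$ it follows from
$\|\Lambda\psi\|\ge c\sqrt T\|\psi\|$ and the estimate of $F$ above.

Let $\rho_1,\rho_2,\dots$ be cutoff functions which vanish on $\{|y|\le r/2\}$
and on $V$ and equal $1$ outside $\{|y|<r\}$, with $\rho_{j+1}=1$ on the
support of $\rho_j$. Since $[X,\rho_j]=O(\hbar)$,
$$
\|\rho_j\psi\|\le Cv^{-1}\|\rho_jX\psi\|+CT^{-1}\|\rho_{j+1}\psi\|
+Ce^{-cT}\|\psi\|
$$
for all $\psi$. The last term occurs only for the cones. As $v\ge T^{1/3}$,
iteration gives $\|\rho_1\psi\|\le C_kT^{-k/3}\sum_{j\le k}\|X^j\psi\|$.

In a product of resolvents $X_+$ occurs at most $\dim B$ times. Hence a
product of $\rho_1$ with $k$ resolvents is $O(|z|^{c_k}T^{c-k/3})$, with $c$
independent of $k$. By the same argument for the adjoints, $\rho_1$ may stand
on either side. Now use
$$
\varphi(X)=\frac1{2\pi i}\int(1-z)^{2k}\varphi(z)\sG(z)\sG(1)^{2k}dz,\qquad
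\sG\rho-\rho\,\sG^N=\sG\,(X\rho-\rho X^N)\,\sG^N.
$$
Up to $O(e^{-cT})$, the operator $X\rho-\rho X^N$ is supported where
$\rho_1=1$. When $\rho$ is moved through the resolvents, each resulting term
has at least $k$ of them on one side of this operator. This proves the claims
in operator norm.

The trace norms of $\varphi(X)$ and $\varphi(X^N)$, and of $\varphi(X^N)f$ when
there is no cone, are $O(T^c)$ by Weyl's law and Lemma~\ref{L:apriori}.
Factoring $\varphi$ gives the remaining claims.
\end{proof}

\subsection{Proof of Proposition~\ref{P:large}}

Let $u\ge1$. For the cones, extend $P$ by $1$ and $D$ by $0$ on $V$. On
$\ker P$ we have $\|D\psi\|\ge\sqrt{u/2}\,\|\psi\|$, so
$u^{1/2}\|(1-P)\sG\|$ is tempered. Since $F$ is odd in $Y$, we have $PFP=0$.
Thus $PX^NP$ is the operator of $\Sigma$, or by \eqref{E:Piota} that of the
cone of $\sigma$. From \eqref{E:cauchy}, \eqref{E:compress} and
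Lemma~\ref{L:apriori} we get
\begin{equation}\label{E:conv}
\|\varphi(X^N)-\varphi(PX^NP)P\|_1\le C(t+t^{-1})^cT^{-1/2}.
\end{equation}
When there is no cone, we may insert $q(Y)=Tq(y)$ in the corresponding
supertraces, by factoring $\varphi$ and using Lemma~\ref{L:apriori} with
$k=2$. We have $Pq(Y)P=\nu_0P$ and $f=f|_\Sigma+q$. So (1) follows from
Lemmas~\ref{L:apriori} and~\ref{L:loc} and the McKean--Singer argument.

For (2), consider first the segment $t=1$. The functions $\str(\Pi h'(X))$ for
$\phi_T$ and for $\sigma$ differ by $O(T^{-1/2})$, by Lemma~\ref{L:loc} and
\eqref{E:conv}. They also differ by $O(sT^c)$, since both equal $-\chi$ at
$s=0$. The integral of their difference against $ds/s$ is therefore
$O(T^{-1/2}\log T)$.

On the curve $s=\sqrt t$ the integrands differ by $O(t^cT^{-1/2})$. This
disposes of $t\le T^\epsilon$ for small $\epsilon>0$. The cone of $\sigma$ is
acyclic. So Lemma~\ref{L:loc} and \eqref{E:conv} show that
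$\|e^{X_0^2}\|\le1-c$ for the cone of $\phi_T$ at $s=t=1$, uniformly for large
$T$. With this spectral gap the integrand is $O((tT)^Ce^{-ct})$ for all
$t\ge1$, and the range $t\ge T^\epsilon$ is negligible.\qed

\subsection{Two asymptotic expansions}

\begin{lemma}\label{L:exp}
Let $\hbar\le1$, $j\in\{0,1\}$ and $K\ge1$.
\begin{enumerate}
\item For $u\le1$, the form $\Phi_j$ is a finite sum of terms
$$
\hbar^iu^k\int_{Z_\gamma}p_{ik}(x,\eta)\,e^{-|\eta|^2/4}\,dx,
\qquad i\in\Z,\quad k\ge0,
$$
up to $O(\hbar^{-c}(\hbar+u)^K)$. Here $p_{ik}$ is smooth in $x$ and
polynomial in $\eta$, and $c$ does not depend on $K$.
\item For $T$ large, $\str(q(Y)\varphi_j(X^N))$ is a finite sum
$\sum_{i<K}\hbar^ic_i(u)$, up to $O(\hbar^K(1+u^{-c_K}))$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (1) let $L=-X^2$ on $Z$, and $\cW=|\eta|^2/4$. In case (2) let
$L=-(X^N)^2$, viewed as an operator on a fibre of $\Sigma$ with coefficients
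in $\cH$, and $\cW=u\cN/2$. In local coordinates, and in orthonormal frames of
$N^\pm$ in case (2),
$$
L=\cW-\tfrac14\sum g^{ik}\hbar\partial_i\,\hbar\partial_k
+\sum b_i\,\hbar\partial_i+b_0.
$$
In case (1) the $b_i$ are polynomials in $\hbar,u$ without constant term. In
case (2) they are polynomials in $\hbar,u^{-1/2},Y,\partial_Y$ which are
divisible by $\hbar$. No positive power of $u$ occurs in case (2), because
$[Q,X^h]=0$ and $\hbar T^{-1/2}=\hbar^2u^{-1/2}$. In both cases the
coefficients are smooth in $x$.

Let $\Op(a)$ have the kernel
$(2\pi\hbar)^{-l}\int e^{i(x-x')\xi/\hbar}a(x,\xi)\,d\xi$, where $l$ is the
dimension. Then $L\Op(a)=\Op((\ell+\cP)a)$, with $\ell=\cW+|\xi|^2/4$ and
$\cP$ a differential operator in $x$ of degree at most one in $\xi$. For a
member $\beta$ of a partition of unity put
$$
a_0(s)=\beta e^{-s\ell},\qquad
a_{k+1}(s)=-\int_0^se^{-(s-s')\ell}\cP a_k(s')\,ds'.
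$$
Choose $\beta'$ supported in the chart with $\beta'=1$ on the support of
$\beta$. Let $E_K(s)$ be the sum over all charts of
$\sum_{k<K}\Op(a_k(s))\beta'$. Then $E_K(0)=1$, and Duhamel's formula gives
\begin{equation}\label{E:duhamel}
e^{-L}-E_K(1)=-\sum_{\text{charts}}\int_0^1e^{-(1-s)L}
\Op(\cP a_{K-1}(s))\beta'\,ds.
\end{equation}

Give $\xi$ the weight $1$ and time variables the weight $-2$. Then $\cP$
raises the weight by at most one, and each integration lowers it by two. So
$\cP a_{K-1}(s)$ decays like $|\xi|^{2-K}$, uniformly for $s\le1$, and so do
its derivatives. The trace norm of an operator $\Op(a)\beta'$ is bounded by
$\hbar^{-c}$ times the integrals of a number of derivatives of $a$, where this
number and $c$ depend only on $l$. Applying $1-2L$ to \eqref{E:duhamel} gives
a remainder of the same type, so it suffices to discuss $e^{-L}$.

In case (1) we have $\hbar\partial_x\eta=u\,\partial_x\grad f$. By induction,
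$a_k$ is $e^{-s\ell}$ times a polynomial in $s,\xi,\eta,\hbar,u$ which
vanishes to order $k$ in $(\hbar,u)$. Also $\|e^{-sL}\|=O(\hbar^{-c})$ by
\eqref{E:cauchy}. So \eqref{E:duhamel} has trace norm
$O(\hbar^{-c}(\hbar+u)^K)$.

In case (2) the operators $e^{-s\cW}$ are contractions commuting with
$\Lambda$, and $\|e^{-sL}\|$ is tempered. Let $\Delta$ denote
\eqref{E:duhamel}, and suppress tempered factors. For some $k=k(K)$ we get
$\|\Delta\Lambda^{-k}\|_1=O(\hbar^{K-c})$. Every term of $E_K(1)$ contains a
factor $e^{-s\cW}$ with $s\ge1/K$, which absorbs any power of $\Lambda$. With
Lemma~\ref{L:apriori} this gives $\|\Delta\Lambda^{k+4}\|_1=O(\hbar^{-c})$.
Splitting the spectrum at $\Lambda^{k+2}=\hbar^{-K/2}$, we obtain
$\|\Delta\Lambda^2\|_1=O(\hbar^{K/2-c})$. Again $c$ does not depend on $K$.

So we may replace $e^{-L}$ by $E_K(1)$ with $K$ large. The kernel of
$\Op(a_k(1))$ is $\hbar^{-l}$ times a Schwartz function of $(x-x')/\hbar$.
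Hence its $\gamma$--trace localizes at the fixed point set. Write
$x=\exp_{x_0}(\hbar w)$, with $w$ normal to that set, and apply Taylor's
formula. In case (1) we have $\eta(x)=\eta(x_0)+u\,\eta_1(x_0,\hbar,w)$, where
$\eta_1$ and its derivatives grow polynomially in $w$, and we expand in
$\hbar$ and $u$. In case (2) we expand in $\hbar$, and all derivatives are
tempered.
\end{proof}

In (1) substitute $u=\hbar v$. Since $|\grad f|^2=|y|^2$ near $\Sigma$,
Laplace's method expands each integral in integer powers of $v$. Taking $K$
large and integrating in $T$ proves Proposition~\ref{P:small}, except for the
formula for $\Psi_0$. By (2) and Lemmas~\ref{L:apriori} and~\ref{L:loc},
Proposition~\ref{P:middle} follows once we know that, for each fixed $u$,
\begin{equation}\label{E:fixedu}
\lim_{t\to0}\str\bigl(Tq\,\varphi_j(X^N)\bigr)=\langle\Xi_j(u)\rangle.
\end{equation}
Here and below, forms on $B$ are no longer rescaled. No uniformity in $u$ or
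$v$ is needed any more.

\subsection{The leading coefficients}\label{AA:getzler}

For fixed $v$, respectively fixed $u$, write the parametrix above in the
variable $w=(x-x_0)/\hbar$, which in the second case includes $y/\hbar$. Its
Taylor series in $\hbar$ is the formal power series solution of the heat
equation, and its coefficients are polynomials times a Gaussian. This
solution can be computed in any coordinates and any trivialization. So
Getzler's rescaling applies to it as a formal operation.

We recall what is needed from \cite[Theorem~3.11]{BL95} and
\cite[Chapter~10]{BGV92}. The superconnection $C=\frac12(A+A^*)$ satisfies
$C^2=-X^2$. Let $\omega=\mu^{-1}\nabla\mu$. Let $T^*M$ act by
$\mathbf m(e^i)=\frac\hbar2c(e_i)$ on vertical covectors, and by exterior
multiplication on $T^*B$. Let $\nabla^t$ be the connection in the Lichnerowicz
formula for $C_{t,0}^2$. It is compatible, through $\mathbf m$, with a torsion
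free connection on $M$ which extends the connection of $TZ$, and
$$
X_{t,0}=\frac\hbar2\sum_i\hat c(e_i)\nabla^t_{e_i}-\frac12\mathbf m(\omega).
$$
Use normal coordinates $\exp_{x_0}(\hbar w)$, and trivialize by radial
$\nabla^t$--parallel transport. Replace $\mathbf m(e^i)$ by
$e^i\wedge{}-\frac t4i_{e_i}$ for $e_i$ in a chosen subspace of $T_{x_0}Z$.
Then, as $t\to0$,
\begin{equation}\label{E:getzler}
\hbar\nabla^t_{e_i}\to\partial_i+(Rw)_i,\qquad
C_{t,0}^2\to\cL(R)-\tfrac14\omega^2.
\end{equation}
Here $R$ is the curvature of $TZ$, and forms are restricted to the sum of
$T^HM$ and the chosen subspace.

The Witten deformation gives $C_{t,T}=C_{t,0}+\frac12\hat c(\eta)$. So, for a
frame $e_a$ of $TM$,
\begin{equation}\label{E:witten}
C_{t,T}^2=C_{t,0}^2+\tfrac14|\eta|^2
+\tfrac12\sum_a\mathbf m(e^a)\hat c(\nabla_{e_a}\eta)+O(\hbar|\eta|).
\end{equation}

\subsubsection*{The coefficient $\Psi_0$.}
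Add $v$ to the base. From $X_{t,T}=X_{t,0}+[C_{t,T},Tf]$ we get
$$
\theta=\str\bigl(X_{t,0}e^{-C_{t,T}^2}\bigr)
+d\str\bigl(Tfe^{-C_{t,T}^2}\bigr).
$$
Thus the left side in Proposition~\ref{P:small} is congruent to the integral
of the first summand over $[0,v]$.

Rescale at $x_0\in M_\gamma$, using the subspace $TZ_\gamma$. Then $X_{t,0}$
tends to $\frac12\sum\hat c(e_i)(\partial_i+(Rw)_i)-\frac12\omega$. The sum
over $i$ is odd in $w$, while the limit of \eqref{E:witten} is even, so this
sum contributes nothing.

The limit of \eqref{E:witten} has three commuting parts. The part
$-\frac14\omega^2$, together with the factor $-\frac12\omega$, gives
$\theta(E,\mu)$. By Mehler's formula, the scalar part of $\cL(R)$ gives the
equivariant $\hat A$--form. The rest is the curvature of the superconnection
$\nabla+\frac12\hat c(\eta)$ on spinors. By the formula of Mathai--Quillen
\cite{MQ86}, it gives the inverse of this $\hat A$--form times $\eta^*\cU$. If
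$\dim Z_\gamma$ is odd, one multiplies by a line first. The universal constant
in front is $1$, because the Witten complex of $|y|^2/2$ has index one and
$\cU$ has integral one. So the first summand tends to $\alpha$, and
$\Psi_0(v)\equiv\int_0^v\alpha$.

\subsubsection*{Proof of \eqref{E:fixedu}.}
Now $v=u/\hbar$. Rescale at $x_0\in\Sigma_\gamma$, using the subspace
$T(\Sigma_\gamma/B)$. For compatible data, the connection of $TZ$ along
$\Sigma$ is the direct sum of the connections of $T(\Sigma/B)$, $N^+$ and
$N^-$. In particular $\cL(R)$ splits, and the Hessian is parallel along
$\Sigma$.

Let $w_N$ be the component of $w$ in $N$. In \eqref{E:witten} we have
$|\eta|^2\to u^2|w_N|^2$, and the terms with $e_a\in N^\pm$ tend to
$\pm\frac u4c(e_a)\hat c(e_a)$. For $e_a\in T\Sigma$ the vector
$\nabla_{e_a}\grad f$ vanishes at $x_0$, and so do its first vertical
derivatives. Indeed, the connection is torsion free and $\grad f(x_0)=0$, so
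these are derivatives of the Hessian along $\Sigma$. The corresponding terms
are therefore $O(v\hbar^2)$ and disappear.

The limit of \eqref{E:witten} is thus the sum of $L_u$ and the operator
\eqref{E:getzler} of $\Sigma\to B$. At any heat time $s$, the latter
contributes $\tr(\gamma|E)\,e(\Sigma_\gamma/B)$. Since $Tq\to uq(w_N)$, the
former contributes $(-1)^{n_-}\det(\gamma|N^-)\,\Xi(s,u)$. This gives
\eqref{E:fixedu} for $j=0$. Applying $1+2\partial_s$ to the formal solution
gives it for $j=1$.\qed

\section{Filtered superconnections}

We prove Corollary~\ref{C:spec}. By Theorem~\ref{T:main} we may use any
model, and we take one as in Theorem~\ref{T:model}(2). For a complex of flat
bundles $(E_r,d_r)$ with metric $m$ and $A_r=\nabla+d_r$, the torsion form of
\cite[Definition~2.20]{BL95} is
$$
\cT(E_r,d_r)=\lim_{a\to0}\Bigl(\int_a^1\theta(A_r,t^\Gamma m)
-\tfrac12\str(\Gamma|E_r)(\log a-\kappa)\Bigr)+\tau(A_r,m).
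$$
Its differential is $\theta(E_{r+1})-\theta(E_r)$. Choose a smooth splitting
$H\cong E_\infty$, let $m_\infty$ be the metric of $E_\infty$, and put
\begin{equation}\label{E:gr}
\cT(E_\infty,H)=\lim_{T\to\infty}\bigl(\tilde\theta(e^{-2Tf}m_\infty,m_H)
+T\str(f|E_\infty)\bigr).
\end{equation}
As in section~\ref{SS:comb}, the limit exists and has differential
$\theta(H,m_H)-\theta(E_\infty,m_\infty)$. We must show that
$$
\Delta=\cT_\comb+\cT_\met-\sum_r\cT(E_r,d_r)-\cT(E_\infty,H)
$$
is exact.

This form is defined for every filtered flat superconnection $A$ of total
degree one whose associated graded $A^0$ has no component of form degree zero.
It is closed by \eqref{E:dcomb}. So its class is independent of the metrics
and of the splittings of the filtrations.

Let $A_j$ be the component of $A$ of form degree $j$. Parallel transport by
$A_1$ identifies the filtered complexes $(V_b,A_0)$, so all ranks are
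constant. Choosing invariant complements, we split $(V,A_0)$ into summands of
two kinds. A summand of type $(k,p)$ lies in degree $k$ and filtration $p$,
and has zero differential. A summand of type $(k+\frac12,p,p')$, with $p<p'$,
is an isomorphism from a bundle in degree $k$ and filtration $p$ to one in
degree $k+1$ and filtration $p'$. Order the types lexicographically, by
decreasing first entry and then by increasing $p$ and $p'$.

The off-diagonal components of $A_1$ are filtered chain maps of degree zero,
so they increase the type. The $A_j$ with $j\ge2$ are filtered and lower the
degree, so they increase the type as well. Make the splitting orthogonal, take
$m_H$ to be the Hodge metric, and multiply the metric on the $i$--th summand
by $s^i$. Conjugating back to a fixed metric leaves $A_0$ unchanged and sends
all these components to zero as $s\to0$. For fixed $A_0$ and fixed metric,
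$\Delta$ depends continuously on the other components. We may therefore assume
that there is only one summand.

For a summand of the first kind all terms of $\Delta$ vanish. For one of the
second kind only one $d_r$ is non-zero. There $f=c\,\Gamma$ up to an additive
constant, with $c>0$, and the constant does not contribute since $\chi=0$.
Moreover $\tau(A^0,m)=-\frac\kappa2\str(\Gamma|V)$. The substitution
$t=e^{-2cT}$ now turns $\cT_\comb$ into $\cT(E_r,d_r)$. So $\Delta=0$ in this
case too.\qed

\end{document}
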